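\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Poi}{\operatorname{Poi}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Small gaps of $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting law of the smallest gaps of $\beta$-ensembles on the real line, for every $\beta>0$ and every confining potential with a locally H\"older derivative. The rescaled gaps, marked by their positions, form a Poisson process in the limit. Its intensity is explicit, and the counts converge in total variation at a polynomial rate. Nothing is assumed about the equilibrium measure, and the edges are not removed. We prove the same for the shortest intervals containing any fixed number of particles, and we obtain the Poisson limit for C$\beta$E for all $\beta>0$.
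\end{abstract}

\maketitle

\section{Introduction}

Neighbouring eigenvalues of an $n\times n$ random matrix are typically at distance $1/n$. Because of repulsion, a given gap is shorter than $t/n$ with probability of order $t^{\beta+1}$, where $\beta$ is the Dyson index. If short gaps occur almost independently, the smallest ones should therefore have size $n^{-\frac{\beta+2}{\beta+1}}$ and Poisson statistics. This prediction makes sense for every $\beta>0$, but its known proofs start from exact formulas that require special values of $\beta$.

We consider two families of point processes. Write $\Delta(x)=\prod_{i<j}(x_j-x_i)$. The \emph{$\beta$-ensemble with potential $V$} consists of $n$ particles on $\R$ with joint density
\begin{equation}\label{density}
\frac1{Z_n}\,|\Delta(x)|^\beta\prod_{k=1}^n e^{-\frac{\beta n}{2}V(x_k)} .
\end{equation}
We assume that, for some $\alpha\in(0,1)$,
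\begin{equation}\label{assV}
V\in C^1(\R),\qquad V'\text{ is locally $\alpha$-H\"older},\qquad \liminf_{|x|\to\infty}\frac{V(x)}{\log|x|}>2 .
\end{equation}
The empirical measure converges to the equilibrium measure $\mu_V$, which has a continuous density $\rho_V$ (see Section \ref{sec:pre}). The Gaussian ensemble G$\beta$E is the case $V(x)=x^2/2$, where $\rho_V(x)=\rho_{\rm sc}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. The \emph{circular ensemble} C$\beta$E consists of $n$ angles in $(-\pi,\pi]$ with joint density
\begin{equation}\label{cbe}
\frac{G_1^n}{(2\pi)^nG_n}\,|\Delta(e^{\ii\theta_1},\dots,e^{\ii\theta_n})|^\beta,\qquad G_j:=\Gamma(1+j\beta/2).
\end{equation}

The first results on small gaps concern $\beta=2$ and use determinants. Vinson \cite{V} found the law of the smallest gap of CUE and GUE, and Soshnikov \cite{So} treated translation invariant determinantal processes. Ben Arous and Bourgade \cite{BB} proved the joint Poisson limit of sizes and positions for CUE and GUE. Shi and Jiang \cite{SJ} extended it to other unitary invariant ensembles.

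Feng and Wei \cite{FW} used Selberg-type identities to treat C$\beta$E for all positive integers $\beta$, and Feng, Tian and Wei \cite{FTW} obtained the sizes of the smallest gaps of GOE. The closest result to ours is that of Feng, Li and Yao \cite{FLY}. By estimating Pfaffians, they proved the joint Poisson limit of sizes and positions in the bulk of GSE and GOE, so that G$\beta$E is covered for $\beta=1,2,4$. Results for the classical ensembles have been transferred to Wigner matrices \cite{B,LLM} and to several-matrix models \cite{FG}.

For general $\beta>0$, Assiotis and Najnudel \cite{AN} recently found the behaviour of the correlation functions of the $\mathrm{Sine}_\beta$ process when all arguments merge. This determines the mean number of very tight clusters in that process. To our knowledge, the law of the smallest gap was not known for G$\beta$E with $\beta\notin\{1,2,4\}$, nor for C$\beta$E with non-integer $\beta$. We settle both cases here, and on the line we allow any potential satisfying \eqref{assV}.

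\subsection{Main results}
Let $\lambda_1<\dots<\lambda_n$ be the ordered particles of \eqref{density}. Fix an integer $m\ge2$. We study the spacings $\lambda_{i+m-1}-\lambda_i$, so ordinary gaps correspond to $m=2$. Put
\[
\gamma=m-1+\frac{\beta m(m-1)}2,\qquad
\Upsilon_n=\sum_{i=1}^{n-m+1}\delta_{\left(n^{1+1/\gamma}(\lambda_{i+m-1}-\lambda_i),\ \lambda_i\right)} ,
\]
and
\begin{equation}\label{const}
a_m=(\pi\beta)^{\frac{\beta m(m-1)}2}G_1^m\prod_{j=0}^{m-1}\frac{G_j}{G_{m+j}},\qquad
\kappa=\frac{a_m}{(m-2)!}\prod_{j=0}^{m-3}\frac{G_{j+1}G_{j+2}^2}{G_1\,\Gamma\big(2+\frac{(m+j+1)\beta}2\big)} .
\end{equation}

\begin{thm}\label{main}
Let $\beta>0$ and $m\ge2$, and let $V$ satisfy \eqref{assV}. Then $\Upsilon_n$ converges in distribution to the Poisson point process on $[0,\infty)\times\R$ with intensity
\[
\nu(\dd u\,\dd x)=\kappa\,u^{\gamma-1}\rho_V(x)^{\gamma+1}\,\dd u\,\dd x .
\]
Moreover, there is $c=c(\alpha,\beta,m)>0$ with the following property. If
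\begin{equation}\label{setB}
B=\bigcup_{j=1}^N A_j\times I_j,
\end{equation}
where $A_j\subset[0,\log n]$ are Borel sets and $I_j\subset\R$ are disjoint intervals, then
\begin{equation}\label{tv}
d_{\rm TV}\big(\Upsilon_n(B),\Poi(\nu(B))\big)\le Cn^{-c},
\end{equation}
with $C$ depending only on $V,\alpha,\beta,m$ and $N$.
\end{thm}

For $m=2$ the scaling is $n^{\frac{\beta+2}{\beta+1}}$ and the intensity is
\[
\frac1{c_\beta}\,u^\beta\,(2\pi\rho_V(x))^{\beta+2}\,\dd u\,\dd x,\qquad
c_\beta=4\pi^2\Big(\frac2\beta\Big)^{\beta}\,\frac{\Gamma(1+\beta)\,\Gamma(1+3\beta/2)}{\Gamma(1+\beta/2)^3}.
\]
One finds $c_1=48\pi$, $c_2=48\pi^2$ and $c_4=540\pi^2$. Thus \cite[Theorem 1.1]{FLY} is the case $V=x^2/2$, $m=2$, $\beta\in\{1,2,4\}$, restricted to the bulk and without a rate. In Theorem \ref{main} the support of $\rho_V$ may be disconnected, and $\rho_V$ may vanish inside it. The proof gives $c=\alpha^2\min\{\beta,1\}/(1560(\gamma+1))$, which we do not expect to be sharp.

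\begin{cor}\label{kth}
Let $I$ be an interval with $\mu_V(I)>0$, for instance $I=\R$. Let $t_k(I)$ be the $k$-th smallest of the numbers $\lambda_{i+m-1}-\lambda_i$ with $\lambda_i\in I$, and let $b_I=\big(\frac\kappa\gamma\int_I\rho_V^{\gamma+1}\big)^{1/\gamma}$. For each fixed $k\geq 1$,
\[
\sup_{x\ge0}\left|\PP\big(b_I\,n^{1+1/\gamma}\,t_k(I)\le x\big)-\int_0^x\frac{\gamma}{(k-1)!}\,y^{k\gamma-1}e^{-y^\gamma}\dd y\right|=O(n^{-c}).
\]
\end{cor}

The next statement is due to Feng and Wei \cite{FW} when $m=2$ and $\beta$ is an integer.

\begin{thm}\label{circ}
Let $\beta>0$ and $m\geq2$. Let $\theta_1<\dots<\theta_n$ be sampled from C$\beta$E and put $\theta_{i+n}=\theta_i+2\pi$. Then $\sum_{i=1}^n\delta_{(n^{1+1/\gamma}(\theta_{i+m-1}-\theta_i),\,\theta_i)}$ converges in distribution to the Poisson point process on $[0,\infty)\times[-\pi,\pi]$ with intensity $\kappa(2\pi)^{-\gamma-1}u^{\gamma-1}\dd u\,\dd\theta$.
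\end{thm}

The proof has two steps. Both are carried out for a class of \emph{regular} ensembles (Definition \ref{reg}), to which the two models are reduced in Section \ref{sec:pre}. A regular ensemble has a limiting density $\rho$, which takes the place of $\rho_V$. Fix $R\ge1$ and put
\[
\ep_0=\alpha^2/24,\qquad \ep_1=\ep_0/13,\qquad \beta_*=\min\{\beta,1\},\qquad \chi(u)=(1-u)_+ .
\]
We first count spacings on an intermediate scale $\tau/n$, where they are still numerous:
\[
T_n(I,\tau)=\frac1n\sum_{i\le n-m+1:\ \lambda_i\in I}\chi\Big(\frac{n(\lambda_{i+m-1}-\lambda_i)}{\tau}\Big).
\]

\begin{lem}\label{lln}
For a regular ensemble, uniformly in $\tau\in(0,1]$ and in intervals $I\subset[-R,R]$,
\[
\E\left|T_n(I,\tau)-\frac{\kappa\,\tau^\gamma}{\gamma(\gamma+1)}\int_I\rho^{\gamma+1}\right|\lesssim n^{-\ep_1}+\tau^{\gamma+\beta_*}.
\]
\end{lem}

We then show that the extreme spacings behave like a random thinning of the intermediate ones.

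\begin{lem}\label{thin}
Consider a regular ensemble and a set $B$ as in \eqref{setB} with all $I_j\subset[-R,R]$. Put $\tau=n^{-\ep_1/(\gamma+1)}$, $W=\Upsilon_n(B)$ and
\[
\Theta=\frac{\gamma(\gamma+1)}{\tau^\gamma}\sum_{j=1}^NT_n(I_j,\tau)\int_{A_j}u^{\gamma-1}\dd u .
\]
Then $|\E[Wf(W)-\Theta f(W+1)]|\lesssim\tau^{1/5}$, uniformly in $B$ and in $f:\mathbb Z_{\ge0}\to[-1,1]$.
\end{lem}

Together these lemmas say that $W$ nearly satisfies the Chen--Stein identity of the Poisson law. Lemma \ref{thin} rests on the homogeneity of $\Delta$. Given its position and the other particles, the diameter of an isolated cluster has density nearly proportional to $u^{\gamma-1}$. The factor of proportionality is random, but it is the same on the extreme and the intermediate scale, and so it never has to be computed.

For Lemma \ref{lln} any polynomial rate is enough. We condition on the particles outside a block of $K$ consecutive ones, $K$ being a small power of $n$. On a likely convex set, the conditional law is dominated by $e^{CK^{8/11}}$ times a log-concave law that does not depend on $V$. Spacing statistics concentrate under the latter strongly enough to absorb this factor. Their typical value is therefore universal, and we compute it in C$\beta$E.

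Several ideas are borrowed. Conditioning on the exterior of a block goes back to Bourgade, Erd\H os and Yau \cite{BEY}. Our local law adapts the moment argument of Bourgade, Mody and Pain \cite{BMP} to rough potentials. Convexity of the energy in the gaps was used by Erbar, Huesmann and Lebl\'e \cite{EHL}; with \cite{LS}, their result gives a qualitative law of large numbers for local statistics under assumptions on $\mu_V$. The passage from the Pr\'ekopa--Leindler inequality to concentration is Maurey's \cite{Ma}, and Johnston \cite{J} applied that inequality to the Vandermonde factor to bound large gaps. Comparing a cluster with one particle of higher charge, as in Lemma \ref{fusion}, is the approach of \cite{FW,AN}.

\bigskip
\emph{Notation.} We write $X\lesssim Y$ or $X=O(Y)$ when $|X|\le CY$, where $C$ may depend on the ensemble and on parameters declared fixed, but not on $n$. We always take $n$ large. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every fixed $D$. The $L^q(\PP)$ norm is $\|\cdot\|_q$, and $\|\phi\|_{C^\vartheta}$ is the supremum norm plus the $\vartheta$-H\"older seminorm on $\R$. We denote by $\xi_1,\dots,\xi_n$ the particles listed in uniformly random order, and we put $\mu_n=\frac1n\sum_i\delta_{\lambda_i}$. Throughout, $z=x+\ii\eta$.

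\section{Preliminaries}\label{sec:pre}

\subsection{Classical results}
We use the following facts.

\emph{Equilibrium measure} \cite[Chapter I]{ST}. Under \eqref{assV}, the functional $\int V\dd\mu-\iint\log|x-y|\,\dd\mu\,\dd\mu$ has a unique minimizer $\mu_V$ among probability measures, and its support is compact. For some constant $\ell$, the function
\begin{equation}\label{EL}
V_{\rm eff}(x)=V(x)-2\int\log|x-y|\,\dd\mu_V(y)-\ell
\end{equation}
is nonnegative, and vanishes on the support, outside a set of zero capacity.

\emph{Chen--Stein equation} \cite[Section 1.1]{BHJ}. For $b\ge0$ and $A\subset\mathbb Z_{\ge0}$ there is $f$ with $|f|\le1$ and $bf(k+1)-kf(k)=\one_A(k)-\PP(\Poi(b)\in A)$. Hence, for bounded $W$ with values in $\mathbb Z_{\geq 0}$,
\begin{equation}\label{stein}
d_{\rm TV}(W,\Poi(b))\le\sup_{|f|\le1}|\E[bf(W+1)-Wf(W)]| .
\end{equation}

\emph{Pr\'ekopa--Leindler inequality} (see \cite{Ma}). If $f_0,f_1,f_2\ge0$ are measurable on $\R^d$ and $f_0(\frac{y+y'}2)^2\ge f_1(y)f_2(y')$ for all $y,y'$, then $(\int f_0)^2\ge\int f_1\int f_2$.

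\emph{Markov's polynomial inequality} \cite[Chapter 5]{BE}. A real polynomial $p$ satisfies $\sup_J|p'|\le2(\deg p)^2|J|^{-1}\sup_J|p|$ on any compact interval $J$.

\emph{Smoothing inequalities.} If $\mu$ is a probability measure on $\R$ with bounded density, Esseen's inequality \cite[Chapter XVI]{Fe} gives
\begin{equation}\label{esseen}
\sup_{I\text{ interval}}|\mu_n(I)-\mu(I)|\lesssim\frac1n+\int_0^n|\widehat\mu_n(t)-\widehat\mu(t)|\frac{\dd t}t .
\end{equation}
On the circle, with $\mu$ uniform, the same bound holds with a sum over $t=1,\dots,n$ in place of the integral. This is the Erd\H os--Tur\'an inequality \cite[Chapter 1]{Mo}.

\emph{Selberg and Morris integrals} \cite[Chapter 4]{Fo}. The Selberg integral gives
\begin{equation}\label{selberg}
\kappa=a_m\int_{0<t_2<\dots<t_{m-1}<1}|\Delta(0,t_2,\dots,t_{m-1},1)|^\beta\,\dd t,
\end{equation}
where the integral is $1$ if $m=2$. For C$\beta$E with $n$ points and an integer $k\ge1$, the Morris integral gives
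\begin{equation}\label{morris}
\E\prod_{j=1}^n|1-e^{\ii\theta_j}|^{k\beta}=\prod_{j=0}^{n-1}\frac{G_jG_{j+2k}}{G_{j+k}^2}=\prod_{j=0}^{k-1}\frac{G_j\,G_{n+k+j}}{G_{k+j}\,G_{n+j}} .
\end{equation}

\subsection{The limiting density}
In this subsection $\|V'\|_{C^\alpha}<\infty$. Put
\[
k_z(t)=\frac{V'(t)-V'(x)}{t-z}.
\]
Let $0\le\eta\le\sigma\le1$ with $\sigma>0$, and let $d=\max\{|t-x|,\eta\}$. Then
\[
|k_z(t)|\lesssim d^{\alpha-1}\lesssim\int_d^\infty h^{\alpha-2}\dd h,
\]
\[
|k_z(t)-k_{x+\ii\sigma}(t)|\lesssim d^{\alpha-1}\min\{1,\sigma/d\}\lesssim\int_d^\infty h^{\alpha-2}\min\{1,\sigma/h\}\,\dd h .
\]
Suppose that $\tilde\mu$ is a random probability measure, $\Lambda\ge1$, and $\|\tilde\mu([x-h,x+h])\|_q\le\Lambda h$ for $h\ge\eta$. By Fubini's theorem and Minkowski's inequality,
\begin{equation}\label{kernel}
\Big\|\int|k_z|\,\dd\tilde\mu\Big\|_q\lesssim\Lambda,\qquad
\Big\|\int|k_z-k_{x+\ii\sigma}|\,\dd\tilde\mu\Big\|_q\lesssim\Lambda\sigma^\alpha .
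\end{equation}
The hypothesis is automatic for $h\ge1$. For smaller $h$ we check it with
\begin{equation}\label{mass}
\tilde\mu([x-h,x+h])\le2h\,\im\int\frac{\dd\tilde\mu(t)}{t-x-\ii h}.
\end{equation}
Note also that $k_{x+\ii\sigma}(t)$ has $C^\alpha$ norm $O(\sigma^{-2})$, both as a function of $t$ and as a function of $x$.

The formula in the next lemma is classical; see \cite{DKM,PS}.

\begin{lem}\label{dens}
Let $\mu$ be a probability measure whose Stieltjes transform $s(z)=\int(t-z)^{-1}\dd\mu(t)$ satisfies
\begin{equation}\label{quad}
s(z)^2+\int\frac{V'(t)}{t-z}\,\dd\mu(t)=0,\qquad\eta>0 .
\end{equation}
Put $r(z)=\int k_z\,\dd\mu$. Then $r$ is well defined, bounded and H\"older on $\R$, and $\mu$ has the density
\[
\rho(x)=\frac1\pi\sqrt{\big(r(x)-V'(x)^2/4\big)_+},\qquad\text{with}\quad\|\rho\|_{C^{4\ep_0}}<\infty .
\]
\end{lem}

\begin{proof}
Equation \eqref{quad} reads $s^2+V'(x)s+r(z)=0$. For $\eta_0>0$ let $\Lambda=1+2\sup_{\eta_0\le\eta\le1}|s(z)|$, which is finite. By \eqref{kernel} and \eqref{mass} we get $\Lambda^2\lesssim\Lambda$, uniformly in $\eta_0$. So $s$ is bounded and $\mu$ has a bounded density.

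Now \eqref{kernel} applies with $\eta=0$. It shows that $r(x)$ is bounded and that $|r(x+\ii\sigma)-r(x)|\lesssim\sigma^\alpha$. Hence $(s(z)+V'(x)/2)^2$ tends to the real number $V'(x)^2/4-r(x)$ as $\eta\downarrow0$, and Stieltjes inversion gives the formula for $\rho$. Finally $|r(x)-r(x')|\lesssim\sigma^\alpha+\sigma^{-2}|x-x'|^\alpha$. The choice $\sigma=|x-x'|^{\alpha/3}$ for $|x-x'|\le1$ shows that $r$ is $\alpha^2/3$-H\"older. Thus $\rho$ is H\"older with exponent $\alpha^2/6=4\ep_0$.
\end{proof}

\subsection{Regular ensembles}

\begin{defn}\label{reg}
Consider the densities \eqref{density} with $V$ replaced by $v_nV$, where $v_n=1+O(1/n)$ and $\|V'\|_{C^\alpha}<\infty$. We call this ensemble \emph{regular} if there is a probability measure $\mu$ satisfying \eqref{quad}, such that $\mu(|x|>T)\lesssim1/T$ for $T\geq 1$ and
\begin{equation}\label{kolm}
\sup_{I\text{ interval}}|\mu_n(I)-\mu(I)|\le n^{-3/8}\qquad\text{w.o.p.}
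\end{equation}
\end{defn}

On the event \eqref{kolm}, for all intervals $I$, all $\vartheta\in(0,1]$ and all $\phi$,
\begin{equation}\label{global}
\Big|\int_I\phi\,\dd(\mu_n-\mu)\Big|\lesssim n^{-\vartheta/8}\|\phi\|_{C^\vartheta}.
\end{equation}
To see this, cut $I\cap[-n^{1/8},n^{1/8}]$ into $O(n^{1/4})$ intervals of length at most $n^{-1/8}$ and replace $\phi$ by a constant on each. The rest of $I$ has mass $O(n^{-1/8})$ under both measures.

The next lemma uses standard energy estimates; compare \cite{MM,PS}.

\begin{lem}\label{reduce}
(i) Let $V$ satisfy \eqref{assV}. There are $R\geq 1$ and a regular ensemble with $\mu=\mu_V$ whose law is within $O(e^{-n})$ of \eqref{density} in total variation. Moreover $\mu_V([-R,R])=1$, and all particles lie in $[-R,R]$ with probability $1-O(e^{-n})$.

(ii) If $\theta_1,\dots,\theta_n$ are sampled from C$\beta$E, the points $\tan(\theta_i/2)$ form a regular ensemble with $\rho(x)=1/(\pi(1+x^2))$.
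\end{lem}

\begin{proof}
(i) Choose $\ep,C_1>0$ such that $V(x)\ge(2+\ep)\log(1+|x|)-C_1$. Given $\xi_2,\dots,\xi_n$, the density of $\xi_1$ is proportional to $\omega(x)=e^{-\beta nV(x)/2}\prod_{j\ge2}|x-\xi_j|^\beta$. We have $\int_0^1\log|x-y|\,\dd x\ge\log(1+|y|)-C$, so Jensen's inequality gives $\int_0^1\omega\ge e^{-Cn}\prod_{j\geq 2}(1+|\xi_j|)^\beta$. Since $|x-y|\le(1+|x|)(1+|y|)$, the conditional density is at most $e^{Cn}(1+|x|)^{-\ep\beta n/2}$. Here $C$ depends only on $\beta$, $C_1$ and $\max_{[0,1]}V$. Therefore
\begin{equation}\label{conf}
\PP(\max_i|\lambda_i|>R)\le e^{-n}
\end{equation}
for all $R$ beyond a threshold depending only on these quantities and $\ep$. Fix such an $R\ge1$ with $\mu_V([-R,R])=1$.

Take a smooth compactly supported $\varphi:\R\to[0,1]$ equal to $1$ on $[-R,R]$, and put $\tilde V=\varphi V+(1-\varphi)(2+\ep)\log(1+|x|)$. Then $\|\tilde V'\|_{C^\alpha}<\infty$, and \eqref{conf} also holds for $\tilde V$. The two ensembles coincide when conditioned on $[-R,R]^n$, which gives the total variation bound. From now on we consider the ensemble with potential $\tilde V$, and we put $\mu=\mu_{\tilde V}$.

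Push $\mu$ forward by $t\mapsto t+\delta h(t)$, where $h$ is the real or imaginary part of $1/(t-z)$. The derivative of the energy at $\delta=0$ vanishes, and this is \eqref{quad}. By Lemma \ref{dens}, $\mu$ has a bounded density $\rho$. So the function $\tilde V_{\rm eff}$ of \eqref{EL} is continuous, nonnegative everywhere and zero on the support. It is also at least $\ep\log(1+|x|)-C$, whence $\int e^{-\beta n\tilde V_{\rm eff}/2}\lesssim1$.

The joint density is proportional to $\exp\big(-\frac\beta2\mathcal F-\frac{\beta n}2\sum_i\tilde V_{\rm eff}(\xi_i)\big)$, where
\[
\mathcal F=-\sum_{i\ne j}\log|\xi_i-\xi_j|+2n\sum_i\int\log|\xi_i-y|\,\dd\mu(y)-n^2\iint\log|x-y|\,\dd\mu\,\dd\mu .
\]
Under $\mu^{\otimes n}$ the mean of $\mathcal F$ is $O(n)$. As $\rho$ is bounded, Jensen's inequality shows that the normalizing constant is at least $e^{-Cn}$.

Next we replace $\log|y|$ in $\mathcal F$ by the larger function
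\[
\log|y+\ii/n|=-\log n+\int_0^\infty e^{-t/n}(1-\cos ty)\frac{\dd t}t .
\]
The first and third terms decrease. The second changes by $O(n)$, because the difference of the two functions has integral $\pi/n$. Adding the diagonal terms costs $n\log n$. Hence
\[
\mathcal F\ge\mathcal D-Cn\log n,\qquad \mathcal D:=n^2\int_0^\infty e^{-t/n}|\widehat\mu_n(t)-\widehat\mu(t)|^2\frac{\dd t}t .
\]
It follows that $\PP(\mathcal D>C'n\log n)\le e^{-n}$ for $C'$ large. In \eqref{esseen}, use $|\widehat\mu_n-\widehat\mu|\lesssim t$ for $t\le1/n$, which holds w.o.p.\ by \eqref{conf}, and use the Cauchy--Schwarz inequality on $[1/n,n]$. The result is $O(n^{-1/2}\log n)$ w.o.p., which proves \eqref{kolm}.

By \eqref{kolm} and \eqref{conf}, $\mu([-R,R])=1$. So $\mu$ and $\mu_V$ minimize the same functional among measures on $[-R,R]$, and $\mu=\mu_V$.

(ii) The change of variables gives the density \eqref{density} with potential $v_nV$, where $V=\log(1+x^2)$ and $v_n=1+(2/\beta-1)/n$. For the stated $\rho$ we have $s(z)=-1/(z+\ii)$ and $V'\rho=-\rho'$. So the integral in \eqref{quad} equals $-s'=-s^2$. The tail bound on $\mu$ is clear.

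For $|w|=1$ and $0<b<1$ we have $b|1-w|^2\le|1-bw|^2$. Taking $b=e^{-1/n}$ and expanding the logarithm,
\[
\sum_{i\ne j}\log|e^{\ii\theta_i}-e^{\ii\theta_j}|\le Cn\log n-\sum_{t=1}^\infty\frac{e^{-t/n}}t\Big|\sum_je^{\ii t\theta_j}\Big|^2 .
\]
By Jensen's inequality, $\int|\Delta(e^{\ii\theta})|^\beta\dd\theta\ge(2\pi)^n$. So the last series is $O(n\log n)$ w.o.p., and the Erd\H os--Tur\'an inequality gives \eqref{kolm}.
\end{proof}

\section{Local estimates}

In this section the ensemble is regular and $R$ is any fixed number. Put $s_n(z)=\int(t-z)^{-1}\dd\mu_n(t)$ and $r_n(z)=\int k_z\,\dd\mu_n$.

\begin{lem}\label{local}
Fix $\ep>0$. The following hold w.o.p., simultaneously for all $|x|\le R$ and $0<\eta\le n^{\ep_0-1}$:
\begin{gather}
\sum_{j=1}^n\frac1{1+n|\lambda_j-x|}\le n^\ep,\label{crowd}\\
\rho(x)\,\Big|s_n(z)+\frac{V'(x)}2-\ii\pi\rho(x)\Big|\le\frac{n^\ep}{n\eta}.\label{loclaw}
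\end{gather}
\end{lem}

\begin{proof}
Let $x\in\R$ and $1/n\le\eta\le1$. For a polynomial $F$ in $s_n(z)$ and its conjugate, integration by parts along the vector field $(F/(\xi_i-z))_{i\leq n}$ gives the loop equation
\begin{equation}\label{loop}
\E\Big[F\Big(s_n^2+v_n\big(V'(x)s_n+r_n(z)\big)+\frac{2/\beta-1}{n}\,s_n'\Big)\Big]=\frac2{\beta n^2}\,\E\sum_{i}\frac{\partial_{i}F}{\xi_i-z}.
\end{equation}
This is valid for every $\beta>0$. Indeed, the product of the density and the vector field lies in $W^{1,1}_{\rm loc}(\R^n)$, and both this product and its divergence are bounded by a multiple of the density.

Put $P=s_n^2+V'(x)s_n+r(x)$. Since $|s_n'|\le\frac1n\sum_i|\xi_i-z|^{-2}\le|s_n|/\eta$, the inner bracket in \eqref{loop} equals
\[
P+O\Big(|r_n(z)-r(x)|+\frac{1+|s_n|}{n\eta}\Big).
\]
Fix an even $q\geq 2$ and take $F=\overline P|P|^{q-2}$. Then $|\partial_iF|\lesssim|P|^{q-2}(1+|s_n|)/(n|\xi_i-z|^2)$. So the right side of \eqref{loop} is $O\big(\E[|P|^{q-2}(1+|s_n|)^2]/(n\eta)^2\big)$. H\"older's inequality now gives
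\begin{equation}\label{Pbound}
\|P\|_q\lesssim\|r_n(z)-r(x)\|_q+\frac{1+\|s_n\|_q}{n\eta}.
\end{equation}

Let $\Lambda=1+2\sup\|s_n(z)\|_q\le1+2n$, the supremum being over $x\in\R$ and $1/n\le\eta\le1$. By \eqref{kernel}, \eqref{mass} and \eqref{Pbound}, $\|P\|_q\lesssim\Lambda$. Hence $\|s_n\|_q^2\le\|s_n^2\|_q\lesssim\Lambda$, so $\Lambda\lesssim1$. Thus
\begin{equation}\label{wegner}
\|\mu_n([x-h,x+h])\|_q\lesssim h\qquad(h\ge1/n).
\end{equation}
The sum in \eqref{crowd} is at most $\int_{1/n}^\infty h^{-2}\mu_n([x-h,x+h])\,\dd h$, so its $L^q$ norm is $O(\log n)$.

Now let $1/n\le\eta\le n^{\ep_0-1}$ and $\sigma=n^{-\alpha/24}$. Compare $r_n(z)$ successively with $r_n(x+\ii\sigma)$, $r(x+\ii\sigma)$ and $r(x)$. By \eqref{kernel}, \eqref{wegner} and \eqref{global},
\[
\|r_n(z)-r(x)\|_q\lesssim\sigma^\alpha+\sigma^{-2}n^{-\alpha/8}\lesssim n^{-\ep_0}\le\frac1{n\eta}.
\]
Hence $\|P\|_q\lesssim1/(n\eta)$. If $\rho(x)>0$, Lemma \ref{dens} gives $P=(w-\ii\pi\rho(x))(w+\ii\pi\rho(x))$ with $w=s_n+V'(x)/2$. The second factor has modulus at least $\pi\rho(x)$, because $\im w>0$. So the left side of \eqref{loclaw} is at most $|P|$.

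Since $q$ is arbitrary, both estimates hold w.o.p.\ at each point with $\eta\ge1/n$, with $\ep/2$ in place of $\ep$. The quantities involved are H\"older in $z$ with constants polynomial in $n$, so a union bound over a fine grid makes the estimates simultaneous. Finally, for $\eta<1/n$ we have $|\lambda_j-z|\ge\frac\eta2(1+n|\lambda_j-x|)$. In that range \eqref{loclaw} follows from \eqref{crowd} with a smaller $\ep$.
\end{proof}

The bound \eqref{crowd} implies level repulsion with the correct exponent.

\begin{lem}\label{repulsion}
Fix $k\ge2$ and $a,\ep,D>0$. Let $\mathcal S\subset[-R,R]^k$ be a Borel set on which $\max_{i,j}|x_i-x_j|\le n^{-1-a}$. Uniformly in $\mathcal S$, the expected number of $k$-tuples of distinct particles lying in $\mathcal S$ is
\[
\lesssim n^{k+\ep}\int_{\mathcal S}|\Delta(nx_1,\dots,nx_k)|^\beta\,\dd x+n^{-D}.
\]
\end{lem}

\begin{proof}
Let $L=n^{\ep'}$ with $0<\ep'<a$ small. Let $J$ be an interval of length $1/(nL)$ with centre $x_0\in[-R-1,R+1]$. Consider the event
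\[
E_J=\Big\{\sum_{j>k}(1+n|\xi_j-x_0|)^{-1}\le L\Big\}.
\]
Given $(\xi_j)_{j>k}$, the density of $\xi=(\xi_1,\dots,\xi_k)$ is proportional to $|\Delta(x)|^\beta\prod_{i\le k}\omega(x_i)$, where
\[
\omega(t)=e^{-\beta nv_nV(t)/2}\prod_{j>k}|t-\xi_j|^\beta .
\]
Write $\omega=|p|^\beta\omega_1$, where the polynomial $p$ collects the factors with $|\xi_j-x_0|\le1/n$. On $E_J$ we have $\deg p\le2L$, and $|(\log\omega_1)'|\lesssim nL$ on $J$. So $\omega_1$ varies by a bounded factor on $J$. By Markov's polynomial inequality, $|p|\ge\frac12\sup_J|p|$ on some interval $J'\subset J$ of length $|J|/(16L^2)$. Thus $\sup_J\omega\lesssim\inf_{J'}\omega$. Comparing the integrals of the conditional density over $\mathcal S\cap J^k$ and over $(J')^k$, we get
\[
\PP(E_J,\ \xi\in\mathcal S\cap J^k)\lesssim\PP(E_J,\ \xi\in J^k)\,(nL^3)^{k+\frac{\beta k(k-1)}2}\int_{\mathcal S\cap J^k}|\Delta(x)|^\beta\dd x .
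\]
On $E_J$ the interval $J$ contains at most $2L+k$ particles. By exchangeability,
\[
\frac{n!}{(n-k)!}\,\PP(E_J,\ \xi\in J^k)\le(2L+k)^k .
\]
Let $x_0$ run over a grid of mesh $1/(4nL)$. Each point of $\mathcal S$ then lies in at least one and at most five of the cubes $J^k$. All the events $E_J$ hold w.o.p.\ by \eqref{crowd}. Summing over $J$ and taking $\ep'$ small proves the lemma.
\end{proof}

\section{Main lemmas}\label{sec:main}

We first deduce the results on the line from Lemmas \ref{lln} and \ref{thin}. We then reduce Lemma \ref{lln} to two statements about blocks of particles.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{kth}]
Consider a regular ensemble, and let $B,\tau,W,\Theta$ be as in Lemma \ref{thin}. Since $n^{-\ep_1}=\tau^{\gamma+1}$, Lemma \ref{lln} gives
\[
\E|\Theta-\nu(B)|\lesssim N(\log n)^\gamma\,\tau^{\beta_*}.
\]
By Lemma \ref{thin} and \eqref{stein}, $d_{\rm TV}(W,\Poi(\nu(B)))\lesssim\tau^{\beta_*/5}$. In particular, as $R$ is arbitrary, $\Upsilon_n(B)$ converges in law to $\Poi(\nu(B))$ for every finite union $B$ of bounded rectangles. Since $\nu$ has a density, Kallenberg's criterion for simple limits \cite[Chapter 4]{K} shows that $\Upsilon_n$ converges to the Poisson process with intensity $\nu$. This holds for every regular ensemble.

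Theorem \ref{main} follows by Lemma \ref{reduce}(i), which also lets us replace each $I_j$ by $I_j\cap[-R,R]$.

The event in Corollary \ref{kth} is $\{\Upsilon_n([0,x/b_I]\times I)\ge k\}$, and $\nu([0,x/b_I]\times I)=x^\gamma$. The integral there equals $\PP(\Poi(x^\gamma)\ge k)$. So \eqref{tv} covers $x\le b_I\log n$. At $x=b_I\log n$ both distribution functions are $1-O(n^{-c})$, because $\gamma>1$. Monotonicity covers larger $x$.
\end{proof}

From now on
\[
M=n^{\ep_1},\qquad K=\lceil M^{11}\rceil,\qquad h_n=n^{\ep_0-1}=M^{13}/n .
\]
Let $\Omega\subset\R^{K-1}$ be the convex set
\[
\Omega=\big\{e^{-M}\le y_1<\dots<y_{K-1}\le K-e^{-M}:\ |y_j-j|\le M^3\text{ for all }j\big\}.
\]
Let $\Q$ be the probability measure on $\Omega$ with density proportional to $e^{-\beta H}$, where
\[
H(y)=\sum_jU(y_j)-\sum_{i<j}\log(y_j-y_i),\qquad U(y)=y\log y+(K-y)\log(K-y).
\]
The function $U$ is convex. It is the potential created by a uniform charge outside $[0,K]$. For $t>0$ put
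\[
F_t(y)=\sum_{j=1}^{K-m}\chi\Big(\frac{y_{j+m-1}-y_j}t\Big),\qquad\psi_n(t)=\frac1K\,\E_\Q F_t .
\]
For given $\alpha$, $\beta$ and $m$, the function $\psi_n$ is the same for all regular ensembles. We will often use the elementary bound
\begin{equation}\label{loglip}
|\chi(u)-\chi(u')|\le\min\{1,|\log(u/u')|\},\qquad u,u'>0 .
\end{equation}

Call $l$ a \emph{bulk index} if $|\lambda_l|\le R$ and $\rho(\lambda_l)\ge1/M$.

\begin{lem}\label{block}
Consider a regular ensemble and a Borel function $t:\{\rho>0\}\to(0,\infty)$, which may depend on $n$. With overwhelming probability, uniformly in the choice of $t$, every bulk index $l$ satisfies $l+K\le n$, $\lambda_{l+K}-\lambda_l\le h_n$ and
\[
\left|\frac1K\sum_{j=1}^{K-m}\chi\Big(\frac{n\rho(\lambda_l)(\lambda_{l+j+m-1}-\lambda_{l+j})}{t(\lambda_l)}\Big)-\psi_n(t(\lambda_l))\right|\le\frac2M .
\]
\end{lem}

\begin{lem}\label{value}
Uniformly in $t>0$,
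\[
\psi_n(t)=\frac{\kappa\,t^\gamma}{\gamma(\gamma+1)}+O\big(t^{\gamma+\beta_*}+M^{-1}\big).
\]
\end{lem}

To pass from blocks to intervals, note that for numbers $\chi_i\in[0,1]$, $i\geq 1$, and a set $\mathcal I\subset\{1,\dots,n\}$ of consecutive integers,
\begin{equation}\label{slide}
\Big|\sum_{l\in\mathcal I}\chi_l-\sum_{l\in\mathcal I}\frac1K\sum_{j=1}^{K-m}\chi_{l+j}\Big|\le K+\frac{mn}K\lesssim\frac nM .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lln}]
By \eqref{global}, w.o.p.\ the number of non-bulk indices with $|\lambda_l|\le R$ is at most
\[
n\int_{[-R,R]}(2-M\rho)_+\,\dd\mu_n\lesssim n\big(M^{-1}+Mn^{-\ep_0/2}\big)\lesssim n/M .
\]
Apply \eqref{slide} to $\chi_i=\chi(n(\lambda_{i+m-1}-\lambda_i)/\tau)$, with $\chi_i=0$ for $i>n-m+1$. Then use Lemma \ref{block} with $t(x)=\tau\rho(x)$, followed by Lemma \ref{value}. We obtain, w.o.p.,
\begin{align*}
T_n(I,\tau)&=\frac1n\sum_{l\text{ bulk},\ \lambda_l\in I}\psi_n(\tau\rho(\lambda_l))+O(M^{-1})\\
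&=\frac{\kappa\,\tau^\gamma}{\gamma(\gamma+1)}\int_I\rho^\gamma\,\dd\mu_n+O(\tau^{\gamma+\beta_*}+M^{-1}).
\end{align*}
By \eqref{global}, the last integral is $\int_I\rho^{\gamma+1}+O(n^{-\ep_0/2})$. Since $0\le T_n\le1$, the exceptional event is negligible in expectation.
\end{proof}

Lemmas \ref{block} and \ref{value} are proved in Section \ref{sec:lead}, and Lemma \ref{thin} in Section \ref{sec:err}.

\section{Estimates of the leading order term}\label{sec:lead}

\subsection{Concentration under $\Q$}

\begin{lem}\label{conc}
For all $t,u>0$, we have $\Q(|F_t-K\psi_n(t)|>u)\le2e^{-\beta u^2/(5K)}$.
\end{lem}

\begin{proof}
Let $y,y'\in\Omega$. For $1\leq j\le K-m$, let $w_j=\log\frac{y_{j+m-1}-y_j}{y'_{j+m-1}-y'_j}$, and let $b_j$ be the $j$-th term of $F_t(y)-F_t(y')$. By \eqref{loglip}, $|b_j|\le\min\{1,|w_j|\}$. Every term of $H$ is convex. Keeping only the pairs $(j,j+m-1)$, we get
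\[
\frac{H(y)+H(y')}2-H\Big(\frac{y+y'}2\Big)\ge\sum_j\log\cosh\frac{w_j}2\ge\frac1{10}\sum_jb_j^2 .
\]
For real $h$ we have $hb_j/2\le\beta b_j^2/10+5h^2/(8\beta)$. Therefore
\[
e^{hF_t(y)-\beta H(y)}\,e^{-hF_t(y')-\beta H(y')}\le e^{5h^2K/(4\beta)}\,e^{-2\beta H(\frac{y+y'}2)} .
\]
Since $\Omega$ is convex, the Pr\'ekopa--Leindler inequality gives $\E_\Q e^{hF_t}\,\E_\Q e^{-hF_t}\le e^{5h^2K/(4\beta)}$. By Jensen's inequality, $\E_\Q e^{h(F_t-\E_\Q F_t)}$ obeys the same bound. Chernoff's bound with $h=\pm2\beta u/(5K)$ finishes the proof.
\end{proof}

\subsection{The conditional law of a block}
For $l\le n-K$ put
\[
g=\frac{\lambda_{l+K}-\lambda_l}K,\qquad y_j=\frac{\lambda_{l+j}-\lambda_l}g\quad(1-l\le j\le n-l).
\]
Thus $y_0=0$ and $y_K=K$. Condition on all particles other than $\lambda_{l+1},\dots,\lambda_{l+K-1}$. Then $(y_1,\dots,y_{K-1})$ has density proportional to $|\Delta(y)|^\beta\prod_je^{-\beta U_l(y_j)}$ on $\{0<y_1<\dots<y_{K-1}<K\}$, where
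\[
U_l(y)=\frac{nv_n}2V(\lambda_l+gy)-\sum_{j\notin[1,K-1]}\log|y-y_j| .
\]

\begin{lem}\label{env}
With overwhelming probability, every bulk index $l$ satisfies $l+K\le n$, $Kg\le h_n$, $(y_1,\dots,y_{K-1})\in\Omega$, and
\begin{gather}
|n\rho(\lambda_l)g-1|\le M^3/K,\label{scale}\\
|U_l'(y)-U'(y)|\le M^4\Big(\frac1y+\frac1{K-y}\Big),\qquad0<y<K.\label{force}
\end{gather}
\end{lem}

\begin{proof}
We work on the event of Lemma \ref{local}, with $R+1$ in place of $R$ and with $n^\ep=M$. By Lemma \ref{repulsion} with $k=2$, we may also assume that any two particles in $[-R-1,R+1]$ are at distance at least $2Me^{-M}/n$.

Let $l$ be a bulk index and put $\rho_0=\rho(\lambda_l)\ge1/M$. Within distance $h_n$ of $\lambda_l$, the functions $\rho$ and $V'$ vary by $O(h_n^{4\ep_0})=O(n^{-2\ep_0})$. So \eqref{loclaw} shows that the analytic function
\[
\mathcal E(z)=s_n(z)+V'(\lambda_l)/2-\ii\pi\rho_0
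\]
satisfies
\begin{equation}\label{Ebound}
|\mathcal E(z)|\lesssim\frac{M^2}{n\eta}\qquad\text{for }|x-\lambda_l|\le h_n,\ 0<\eta\le h_n .
\end{equation}

\emph{Positions.} Let $\lambda_l\le b\le\lambda_l+h_n$. Integrate $n\mathcal E$ from $\lambda_l+\ii/n$ to $b+\ii/n$. Moving the path to the other three sides of the rectangle that reaches height $h_n$, we see from \eqref{Ebound} that the integral is $O(M^2\log n)$. Its imaginary part is
\[
\sum_j\big[\arctan (n(b-\lambda_j))-\arctan (n(\lambda_l-\lambda_j))\big]-\pi n\rho_0(b-\lambda_l).
\]
Since $|\arctan u-\frac\pi2\operatorname{sgn}u|\lesssim1/(1+|u|)$, the bound \eqref{crowd} gives
\[
\#\{j:\lambda_l<\lambda_j\le b\}=n\rho_0(b-\lambda_l)+O(M^2\log n).
\]
As $n\rho_0h_n\ge M^{12}$, it follows that $l+K\le n$ and $Kg\le h_n$. Taking $b=\lambda_{l+j}$ gives $n\rho_0g\,y_j=j+O(M^2\log n)$ for $0\le j\le K$. The case $j=K$ gives $n\rho_0g=1+O(M^2\log n/K)$. This proves \eqref{scale}, and also $|y_j-j|\le M^3$. Since $g\le2M/n$, we have $y_1\ge e^{-M}$ and $K-y_{K-1}\ge e^{-M}$. So the block lies in $\Omega$.

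\emph{External field.} The function
\[
\Phi(\zeta)=\frac{ng}2V'(\lambda_l)+\sum_{j\notin[1,K-1]}\frac1{y_j-\zeta}-\log\zeta+\log(K-\zeta)
\]
is analytic in the strip $0<\operatorname{Re}\zeta<K$ and real on $(0,K)$. For $\im\zeta>0$ we have $\int_0^K\frac{\dd t}{t-\zeta}=\ii\pi-\log\zeta+\log(K-\zeta)$. Hence
\[
\Phi(\zeta)=ng\,\mathcal E(\lambda_l+g\zeta)+\ii\pi(n\rho_0g-1)+\Big(\int_0^K\frac{\dd t}{t-\zeta}-\sum_{j=1}^{K-1}\frac1{y_j-\zeta}\Big).
\]
For $0<\im\zeta\le K$, each of the three terms is $O(M^3/\im\zeta)$. For the first two this follows from \eqref{Ebound} and \eqref{scale}. For the third, integrate by parts: the distribution functions of the two measures differ by $O(M^3)$, and $\int_\R|t-\zeta|^{-2}\dd t=\pi/\im\zeta$. By reflection, $|\Phi(\zeta)|\,|\im\zeta|\lesssim M^3$ in the strip for $|\im\zeta|\le K$.

Fix $y\in(0,K)$ and put $d=\frac12\min\{y,K-y\}$. On the circle $|\zeta-y|=d$ we have $|(\zeta-y)^2-d^2|=2d\,|\im\zeta|$. The maximum principle for $((\zeta-y)^2-d^2)\Phi(\zeta)$ therefore gives $|\Phi(y)|\lesssim M^3/d$. Finally,
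\[
U_l'(y)-U'(y)-\Phi(y)=\frac{ng}2\big(v_nV'(\lambda_l+gy)-V'(\lambda_l)\big)=O(Mn^{-2\ep_0})=O(1/K).
\]
This proves \eqref{force}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
Fix $l\le n-K$ and condition as above. The conditioning determines $\lambda_l$, $g$ and $U_l$. Suppose that $l$ is a bulk index and that \eqref{force} holds, and write $t=t(\lambda_l)$ and $\phi=U_l-U$. For $y\in\Omega$,
\[
\sum_{j=1}^{K-1}|\phi(y_j)-\phi(j)|\le M^4\sum_{j=1}^{K-1}\Big(\Big|\log\frac{y_j}j\Big|+\Big|\log\frac{K-y_j}{K-j}\Big|\Big)\lesssim M^8 .
\]
Indeed, $|\log(y_j/j)|$ is $O(M)$ for $j\le2M^3$ and is at most $2M^3/j$ for larger $j$. The other logarithm is symmetric.

So on $\Omega$ the conditional density is at most $e^{CM^8}$ times the density of $\Q$. By Lemma \ref{conc}, the conditional probability that $y\in\Omega$ and $|F_t(y)-K\psi_n(t)|>K/M$ is at most
\[
2\exp\big(CM^8-\beta M^9/5\big).
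\]
Sum over $l$ and use Lemma \ref{env}. We find that w.o.p.\ $|F_t(y)/K-\psi_n(t)|\le1/M$ for all bulk indices. The average in Lemma \ref{block} is obtained from $F_t(y)/K$ by multiplying each argument of $\chi$ by $n\rho(\lambda_l)g$. By \eqref{loglip} and \eqref{scale}, this changes it by at most $2M^3/K\le1/M$.
\end{proof}

\subsection{The value of the constant}
Let $\rho^{\rm c}_k$ be the $k$-point correlation function of C$\beta$E. The next lemma is a quantitative finite-$n$ form of the merging asymptotics in \cite{AN}.

\begin{lem}\label{fusion}
Fix $k\ge2$. Uniformly in $\theta$ and in $|u_1|,\dots,|u_k|\le t\le1$,
\[
\Big(\frac{2\pi}n\Big)^k\rho_k^{\rm c}\Big(\theta+\frac{2\pi u_1}n,\dots,\theta+\frac{2\pi u_k}n\Big)=a_k|\Delta(u)|^\beta\big(1+O(t^{\beta_*}+n^{-1})\big).
\]
\end{lem}

\begin{proof}
By rotation invariance we may take $\theta=0$. Let $w_j=e^{2\pi\ii u_j/n}$, and let $p$ be the characteristic polynomial of C$\beta$E with $n-k$ points. By \eqref{cbe}, the left side equals
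\begin{equation}\label{corr}
\frac{n!}{n^k(n-k)!}\,\frac{G_1^kG_{n-k}}{G_n}\,|\Delta(w_1,\dots,w_k)|^\beta\ \E\prod_{j=1}^k|p(w_j)|^\beta .
\end{equation}
Let $p^*=\sup_{|w-1|\le8/n}|p(w)|$. Cauchy's estimate gives $|p(w_j)-p(1)|\lesssim tp^*$. Therefore
\[
\Big|\prod_j|p(w_j)|^\beta-|p(1)|^{k\beta}\Big|\lesssim t^{\beta_*}(p^*)^{k\beta}\lesssim t^{\beta_*}n^2\int_{|w-1|\le9/n}|p(w)|^{k\beta}\,\dd^2w,
\]
where the last step uses the subharmonicity of $|p|^{k\beta}$. The function $\E|p(w)|^{k\beta}$ is radial and subharmonic, so it is at most $\E|p(1)|^{k\beta}$ in the unit disc. Also $|p(w)|=|w|^{n-k}|p(1/\bar w)|$. Hence $\E|p(w)|^{k\beta}\lesssim\E|p(1)|^{k\beta}$ for $|w|\le1+9/n$, and
\[
\E\prod_j|p(w_j)|^\beta=\big(1+O(t^{\beta_*})\big)\,\E|p(1)|^{k\beta}.
\]
By \eqref{morris} and Stirling's formula, up to factors $1+O(1/n)$,
\[
\E|p(1)|^{k\beta}\approx\Big(\frac{\beta n}2\Big)^{\frac{\beta k^2}2}\prod_{j=0}^{k-1}\frac{G_j}{G_{k+j}},\qquad
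\frac{G_{n-k}}{G_n}\approx\Big(\frac{\beta n}2\Big)^{-\frac{\beta k}2},
\]
and $|\Delta(w_1,\dots,w_k)|^\beta\approx(2\pi/n)^{\beta k(k-1)/2}|\Delta(u)|^\beta$. Substituting in \eqref{corr} gives the constant $a_k$ of \eqref{const}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{value}]
The claim is trivial for $t>1$, since $0\le\psi_n\le1$. Let $t\le1$. Sample $\theta_1<\dots<\theta_n$ from C$\beta$E, extend the sequence by $\theta_{i+n}=\theta_i+2\pi$, and put
\[
X=\frac1n\sum_{i:\,|\theta_i|\le\pi/2}\chi\Big(\frac{n(\theta_{i+m-1}-\theta_i)}{2\pi t}\Big).
\]
We compute $\E X$ in two ways.

First apply Lemma \ref{block} to the regular ensemble $\lambda_i=\tan(\theta_i/2)$, with $R=1$ and the constant function $t$. The bulk indices are those with $|\theta_l|\le\pi/2$. Since $\dd\theta=2\pi\rho(x)\dd x$, inside the block starting at $l$ we have
\[
\theta_{i+m-1}-\theta_i=2\pi\rho(\lambda_l)(\lambda_{i+m-1}-\lambda_i)(1+O(h_n)).
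\]
By \eqref{loglip} and \eqref{slide}, $X=\psi_n(t)\,\mu_n([-1,1])+O(1/M)$ w.o.p. Hence $\E X=\frac12\psi_n(t)+O(1/M)$.

Next use Lemma \ref{fusion}. Extend the sum defining $X$ to all $m$-subsets of the angles, weighted according to their diameters, whose first point lies in $[-\pi/2,\pi/2]$. A non-consecutive subset with nonzero weight spans an arc of length at most $2\pi t/n$ containing a further point. By the case $k=m+1$, such subsets add $O(t^{\gamma+1})$ to the mean. By the case $k=m$ and \eqref{selberg}, the extended sum has mean
\[
\frac\kappa2\int_0^t\chi(u/t)\,u^{\gamma-1}\dd u\,\big(1+O(t^{\beta_*}+n^{-1})\big)=\frac{\kappa\,t^\gamma}{2\gamma(\gamma+1)}+O(t^{\gamma+\beta_*}+n^{-1}).
\]
Comparing the two expressions proves the lemma.
\end{proof}

\section{Estimates of the error terms}\label{sec:err}

In this section we prove Lemma \ref{thin}. Recall that $\tau=n^{-\ep_1/(\gamma+1)}$. Put $\tau_0=n^{-1/\gamma}\log n$, so that $\tau_0\le\tau$ for large $n$.

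For an $m$-element set $S\subset\{1,\dots,n\}$, let
\[
x_S=\min_{i\in S}\xi_i,\qquad d_S=n\big(\max_{i\in S}\xi_i-x_S\big).
\]
With $b(x)=\sum_j\one_{I_j}(x)\int_{A_j}u^{\gamma-1}\dd u\le(\log n)^\gamma$, define
\[
X_S=\one\big\{(n^{1/\gamma}d_S,x_S)\in B\big\},\qquad Y_S=\frac{\gamma(\gamma+1)}{n\tau^\gamma}\,b(x_S)\,\chi(d_S/\tau).
\]
Then $W$ and $\Theta$ are the sums of $X_S$ and of $Y_S$ over the sets $S$ that label consecutive particles. Note that $X_S=0$ unless $d_S\le\tau_0$, that $Y_S=0$ unless $d_S\le\tau$, and that both vanish unless $|x_S|\le R$.

Let $\mathcal G_S$ be the $\sigma$-field generated by $x_S$ and $(\xi_j)_{j\notin S}$. Let $E_S\in\mathcal G_S$ be the event that
\begin{equation}\label{isol}
\min_{j\notin S}n|\xi_j-x_S|>\sqrt\tau\qquad\text{and}\qquad\sum_{j\notin S}\frac1{1+n|\xi_j-x_S|}\le\tau^{-1/4}.
\end{equation}

\subsection{Clusters that are not isolated}
Fix $\ep>0$ and let $t\in\{\tau_0,\tau\}$. Lemma \ref{repulsion} with $k=m$ gives
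\[
\sum_S\PP(|x_S|\le R,\ d_S\le t)\lesssim n^{1+\ep}t^\gamma .
\]
By \eqref{crowd}, w.o.p.\ the second condition in \eqref{isol} holds for all $S$ with $|x_S|\le R$. If the first condition fails, there is a further particle within $\sqrt\tau/n$ of $x_S$. Apply Lemma \ref{repulsion} with $k=m+1$, bounding by $1$ the Vandermonde factors that involve this particle. We get
\[
\sum_S\PP(|x_S|\le R,\ d_S\le t,\ E_S^c)\lesssim n^{1+\ep}t^\gamma\sqrt\tau .
\]
We have $n\tau_0^\gamma=(\log n)^\gamma$ and $Y_S\lesssim(\log n)^\gamma/(n\tau^\gamma)\le\tau(\log n)^\gamma$. Consequently
\begin{equation}\label{errors}
\begin{gathered}
\sum_S\E X_S\lesssim n^{2\ep},\qquad\sum_S\E[X_SY_S]\lesssim n^{2\ep}\tau,\\
\sum_S\E\big[\one_{E_S^c}(X_S+Y_S)\big]\lesssim n^{2\ep}\sqrt\tau .
\end{gathered}
\end{equation}

\subsection{Isolated clusters}
List the particles labelled by $S$ in increasing order as $x_S$, $x_S+u_2/n,\dots,x_S+u_m/n$, so that $u_m=d_S$. Given $\mathcal G_S$, the density of $(u_2,\dots,u_m)$ on $\{0<u_2<\dots<u_m\}$ is proportional to
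\[
|\Delta(0,u_2,\dots,u_m)|^\beta\prod_{i=2}^m\omega(x_S+u_i/n),\qquad\omega(x)=e^{-\beta nv_nV(x)/2}\prod_{j\notin S}|x-\xi_j|^\beta .
\]
On $E_S$, for $x\in[x_S,x_S+\tau/n]$ and $j\notin S$, we have $n|x-\xi_j|\ge\frac14\sqrt\tau\,(1+n|x_S-\xi_j|)$. Hence $|(\log\omega)'(x)|\lesssim n\tau^{-3/4}$, and so $\omega(x)=\omega(x_S)(1+O(\tau^{1/4}))$.

By the homogeneity of $\Delta$, the conditional density of $d_S$ on $(0,\tau]$ is therefore $Z_S\,u^{\gamma-1}(1+O(\tau^{1/4}))$, for some $\mathcal G_S$-measurable $Z_S>0$. Integrating, we find that on $E_S$ both $\E[X_S|\mathcal G_S]$ and $\E[Y_S|\mathcal G_S]$ equal $n^{-1}Z_S\,b(x_S)(1+O(\tau^{1/4}))$. Thus
\begin{equation}\label{match}
\one_{E_S}\big|\E[X_S-Y_S\,|\,\mathcal G_S]\big|\lesssim\tau^{1/4}\,\E[X_S\,|\,\mathcal G_S].
\end{equation}

\subsection{Proof of Lemma \ref{thin}}
Define $W_S$ in the same way as $W$, with the same scaling, but for the configuration $(\xi_j)_{j\notin S}$. It is $\mathcal G_S$-measurable.

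On $E_S\cap\{d_S\le\tau\}$, the particles labelled by $S$ are consecutive. They are at distance at least $(\sqrt\tau-\tau)/n>\tau_0/n$ from all other particles. So no other cluster counted by $W$ meets $S$, and no cluster counted by $W_S$ has points on both sides of $S$. Hence $W=W_S+X_S$ on this event. Using \eqref{errors}, we obtain for $|f|\le1$
\begin{align*}
\E[Wf(W)]&=\sum_S\E\big[\one_{E_S}X_Sf(W_S+1)\big]+O(n^{2\ep}\sqrt\tau),\\
\E[\Theta f(W+1)]&=\sum_S\E\big[\one_{E_S}Y_Sf(W_S+X_S+1)\big]+O(n^{2\ep}\sqrt\tau)\\
&=\sum_S\E\big[\one_{E_S}Y_Sf(W_S+1)\big]+O(n^{2\ep}\sqrt\tau).
\end{align*}
Subtract, and condition the term indexed by $S$ on $\mathcal G_S$. By \eqref{match} and \eqref{errors},
\[
|\E[Wf(W)-\Theta f(W+1)]|\lesssim n^{2\ep}\tau^{1/4}.
\]
This is at most $\tau^{1/5}$ when $\ep$ is small. Lemma \ref{thin} is proved, and with it Theorem \ref{main}. \qed

\section{The case of C$\beta$E}

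We prove Theorem \ref{circ}. Let $\Upsilon_n^{\rm c}$ be the point process in its statement. Let $\Upsilon_n$ be the process built from $\lambda_i=\tan(\theta_i/2)$. This ensemble is regular by Lemma \ref{reduce}(ii). So, as shown in Section \ref{sec:main}, $\Upsilon_n$ converges to the Poisson process with intensity $\kappa u^{\gamma-1}\rho(x)^{\gamma+1}\dd u\,\dd x$, where $\rho(x)=1/(\pi(1+x^2))$.

The map
\[
(u,x)\longmapsto(2\pi\rho(x)u,\ 2\arctan x)
\]
is a homeomorphism from $[0,\infty)\times\R$ onto $[0,\infty)\times(-\pi,\pi)$. It carries this intensity to $\kappa(2\pi)^{-\gamma-1}u^{\gamma-1}\dd u\,\dd\theta$. By the mean value theorem, it sends the atoms of $\Upsilon_n$ to the corresponding atoms of $\Upsilon_n^{\rm c}$, up to an error that tends to $0$ uniformly on compact sets. This proves the convergence on $[0,\infty)\times(-\pi,\pi)$.

Finally, for fixed $T$, Lemma \ref{fusion} with $k=m$ gives
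\[
\E\,\Upsilon_n^{\rm c}\big([0,T]\times\{|\theta|\ge\pi-\ep\}\big)\lesssim T^\gamma\ep,
\]
uniformly in $\ep$ and in large $n$. Letting $\ep\to0$ extends the convergence to $[0,\infty)\times[-\pi,\pi]$. \qed

\end{document}
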